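\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hs}{\widehat{\sigma}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spectral isometries and C$^*$-algebras]{Spectral isometries between C$^*$-algebras and semisimple Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T:A\to B$ be a unital linear surjection between unital complex Banach algebras, with $B$ semisimple. Assume that one of the two algebras is a C$^*$-algebra. We prove:
\begin{enumerate}[$(a)$]
\item If $A$ is semisimple and $T$ preserves the spectral radius, then $T$ is a Jordan isomorphism;
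\item If $T$ maps invertible elements to invertible elements, then $T$ is a Jordan homomorphism.
\end{enumerate}
The first statement contains the conjecture of M. Mathieu and G.J. Schick on spectral isometries. The second solves Kaplansky's problem on invertibility preservers whenever the domain or the range is a C$^*$-algebra. We also show that a unital surjective spectral isometry between arbitrary semisimple Banach algebras preserves the polynomial hull of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of an element in a Banach algebra is defined through the product, but it is not known in general how much of the product can be recovered from the spectrum and the linear structure. In this paper we recover the Jordan product, even from the spectral radius alone, as soon as one of the algebras being compared is a C$^*$-algebra.

The model for results of this kind is Kadison's theorem \cite{Kad}: a unital surjective linear isometry $T$ between C$^*$-algebras satisfies
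$$T(ab+ba)=T(a)T(b)+T(b)T(a)$$
for all $a,b$, that is, it is a \emph{Jordan homomorphism}. Kaplansky \cite{Kap} asked when the same conclusion holds for unital linear maps which send invertible elements to invertible elements. The usual form of his problem concerns surjections between semisimple Banach algebras (see \cite{Aup00}, and \cite{HK} for C$^*$-algebras). The answer is affirmative for positive surjections between C$^*$-algebras \cite{CHNRR}. B. Aupetit \cite{Aup00} settled the case of spectrum-preserving surjections between von Neumann algebras by showing that they preserve idempotents, and his argument also covers domains of real rank zero. More recently, M. Mathieu and F. Schulz \cite{MSz} treated maps from a Banach algebra onto a C$^*$-algebra with a faithful tracial state.

A linear map is a \emph{spectral isometry} if it preserves the spectral radius. Mathieu and Schick \cite{MS02} conjectured that every unital surjective spectral isometry between C$^*$-algebras is a Jordan isomorphism (see also \cite{Mat}). This is known for commutative algebras \cite{Nag}, for the algebra of all operators on a Banach space \cite{BS}, for properly infinite von Neumann algebras \cite{MS03}, and for algebras with a separating family of finite-dimensional irreducible representations \cite{CR}, among other classes. These results depend on a good supply of projections, traces or finite rank elements.

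We take our strategy from the work of M. Apazoglou and A.M. Peralta \cite{AP} on non-surjective isometries, which builds on that of C.-H. Chu and N.-C. Wong \cite{CW} and of Chu and M. Mackey \cite{CM}. They restrict an isometry to the space of continuous functions generated by a single element, and then pass to the second dual, where the missing projections exist. There a corner of the restriction turns out to be multiplicative. We restrict $T$ to the C$^*$-algebra generated by one self-adjoint element and work in the second dual as well. The restriction is no longer surjective, but the surjectivity of $T$ leaves it with a resolvent estimate. This estimate survives in the second dual, and it forces the whole restriction to be multiplicative (Proposition \ref{p local}).

Two further ingredients are needed. To pass from the spectral radius to the spectrum, we prove that a unital surjective spectral isometry between any two semisimple Banach algebras preserves the polynomial hull of the spectrum (Theorem \ref{t hull}). To obtain the resolvent estimate, we show that the norm of the second algebra is automatically controlled by spectral radii of products (Propositions \ref{p transfer} and \ref{p range}).

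The paper ends with the following results. Let $T:A\to B$ be a unital linear surjection onto a semisimple Banach algebra, and let $A$ or $B$ be a C$^*$-algebra. Then:
\begin{enumerate}[$(a)$]
\item $T$ is a Jordan isomorphism if it is a spectral isometry and $A$ is semisimple (Theorem \ref{t isometry});
\item $T$ is a Jordan homomorphism if it maps invertible elements to invertible elements (Theorem \ref{t Kaplansky}).
\end{enumerate}

The account of earlier work above covers the published results known to us. When both algebras are C$^*$-algebras, statement $(b)$ follows from Proposition \ref{p local} alone, and we make no claim of priority over recent preprints for that short special case. We do not solve either problem for two arbitrary semisimple Banach algebras.

\section{Preliminaries: spectral radius and second duals}

All Banach algebras are complex and have a unit of norm one. We write $\sigma(x)$ and $r(x)$ for the spectrum and the spectral radius of $x$. The \emph{polynomial hull} $\hs(x)$ is the complement of the unbounded component of $\C\setminus\sigma(x)$. Equivalently,
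\begin{equation}\label{e hull}
\hs(x)=\{\lambda\in\C: |q(\lambda)|\le r(q(x))\hbox{ for every polynomial }q\}.
\end{equation}
The set $\exp A=\{e^a:a\in A\}$ contains every $x\in A$ with $0\notin\hs(x)$.

We use the following classical facts, for which we refer to \cite[\S\S 3.4, 5.3 and 5.5]{Aup91}.
\begin{enumerate}[(S1)]
\item The spectral radius is upper semicontinuous. If $F$ is a holomorphic function with values in a Banach algebra, then $r\circ F$ is subharmonic (Vesentini).
\item If $r(a+x)=0$ for every quasinilpotent $x$, then $a$ lies in the radical (Zem\'anek).
\item A linear surjection $T$ from a Banach algebra onto a semisimple Banach algebra which satisfies $r(Tx)\le r(x)$ for all $x$ is bounded (Aupetit).
\end{enumerate}

The next lemma is well known (cf. \cite{MS02}).

\begin{lemma}\label{l bounded}
A surjective spectral isometry $T$ between semisimple Banach algebras is a bounded bijection with bounded inverse.
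\end{lemma}

\begin{proof}
If $Ta=0$, then $r(a+x)=r(x)$ for every $x$, so $a=0$ by (S2). Now apply (S3) and the open mapping theorem.
\end{proof}

For an element $b$ in a Banach algebra $B$ we put
$$\nu(b)=\sup\{r(wb): w\in B,\ \|w\|\le1\}.$$
The algebra is semisimple precisely when $\nu$ vanishes only at $0$. We shall call $B$ \emph{uniformly semisimple}, with constant $\kappa$, if $\|b\|\le\kappa\,\nu(b)$ for all $b\in B$. Since $r(b^*b)=\|b\|^2$, every C$^*$-algebra has this property with $\kappa=1$.

\begin{lemma}\label{l nu}
Let $B$ be a Banach algebra, $b,c,y\in B$ and $\delta>0$.
\begin{enumerate}[$(a)$]
\item If $y-w$ is invertible whenever $\|w\|<\delta$, then $\nu(y^{-1})\le1/\delta$.
\item $r(b+c)\le\nu(b)+\|c\|$.
\item If $r(b+tc)\le M$ for all $t\in\C$ with $|t|=\delta$, then $r(c)\le M/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ For $\|w\|\le1$ and $|\zeta|>1/\delta$, the element $\zeta-wy^{-1}=\zeta(y-\zeta^{-1}w)y^{-1}$ is invertible.

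$(b)$ If $|\lambda|>\nu(b)+\|c\|$, then $r((\lambda-c)^{-1}b)\le\nu(b)/(|\lambda|-\|c\|)<1$. Hence $\lambda-c-b$ is invertible.

$(c)$ The subharmonic function $s\mapsto r(sb+c)$ is at most $M/\delta$ on the circle $|s|=1/\delta$, and therefore at $s=0$.
\end{proof}

We turn to second duals. If the operator $b\mapsto f(b\,\cdot)$ from $B$ to $B^*$ is weakly compact for every $f\in B^*$, then $B$ is Arens regular. In that case the product of $B$ extends to a separately weak$^*$ continuous product which makes $B^{**}$ a Banach algebra with the same unit (see \cite[\S 2.6]{Dal}). We also need Haagerup's form of the non-commutative Grothendieck inequality \cite{Haa}: for every bounded bilinear form $V$ on a C$^*$-algebra there are states $\varphi_1,\varphi_2,\psi_1,\psi_2$ such that, for all $x,y$,
\begin{equation}\label{e GT}
|V(x,y)|\le\|V\|\big(\varphi_1(x^*x)+\varphi_2(xx^*)\big)^{1/2}\big(\psi_1(y^*y)+\psi_2(yy^*)\big)^{1/2}.
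\end{equation}

Let $T$ be a bounded linear map from a C$^*$-algebra $A$ to a Banach algebra $B$, and let $h=h^*\in A$. For $f\in B^*$, let $\mu_f$ be the measure on $\sigma(h)$ which represents the functional $g\mapsto f(T(g(h)))$ on $C(\sigma(h))$. For a bounded Borel function $g$ on $\sigma(h)$, define $\Phi_h(g)\in B^{**}$ by
$$\langle\Phi_h(g),f\rangle=\int g\,d\mu_f\qquad(f\in B^*).$$
Thus $\Phi_h$ is the Borel functional calculus of $h$ in $A^{**}$ followed by $T^{**}$. It is linear and bounded, and $\Phi_h(g)=T(g(h))$ for continuous $g$.

\begin{lemma}\label{l bidual}
Let $T$ be a bounded linear map from a C$^*$-algebra $A$ onto a Banach algebra $B$. Then $B$ is Arens regular. Moreover, let $h=h^*\in A$, and let $(g_k)$ be a bounded sequence in $C(\sigma(h))$ converging pointwise to $g$. Put $Y_k=\Phi_h(g_k)-\Phi_h(g)$. Then
$$\lim_k\langle Y_kw_k,f\rangle=\lim_k\langle w_kY_k,f\rangle=0$$
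for every bounded sequence $(w_k)$ in $B$ and every $f\in B^*$.
\end{lemma}

\begin{proof}
Fix $f\in B^*$ and apply \eqref{e GT} to $V(x,y)=f(TxTy)$. Since $T$ is open, there is a constant $C$ with
\begin{equation}\label{e GT2}
|f((Tx)w)|\le C\|w\|\big(\varphi_1(x^*x)+\varphi_2(xx^*)\big)^{1/2}\qquad(x\in A,\ w\in B).
\end{equation}
So $x\mapsto f((Tx)\,\cdot)$ factors through a Hilbert space and is weakly compact. The unit ball of $B$ lies in the image of a ball of $A$, and hence $b\mapsto f(b\,\cdot)$ is weakly compact too. This proves the first assertion.

Let $m$ be the positive measure on $\sigma(h)$ induced by $\varphi_1+\varphi_2$. By \eqref{e GT2},
$$|\langle\Phi_h(g_k-g_l)w,f\rangle|\le C\|w\|\,\|g_k-g_l\|_{L^2(m)}.$$
By dominated convergence, $\Phi_h(g_l)\to\Phi_h(g)$ in the weak$^*$ topology and $g_l\to g$ in $L^2(m)$. Letting $l\to\infty$ we get $|\langle Y_kw,f\rangle|\le C\|w\|\,\|g_k-g\|_{L^2(m)}$, which gives the first limit. The second follows in the same way from the other factor in \eqref{e GT}.
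\end{proof}

\section{Spectral isometries between Banach algebras}

No involution is needed in this section. Throughout it, $A$ and $B$ are Banach algebras and $T:A\to B$ is a bounded, bijective, unital spectral isometry. We fix $K\ge1$ with $\|T\|,\|T^{-1}\|\le K$.

Since $r(x-\lambda)=r(Tx-\lambda)$ for all $\lambda$, every closed disc $D\subset\C$ satisfies
\begin{equation}\label{e disc}
\sigma(x)\subseteq D\iff\sigma(Tx)\subseteq D\qquad(x\in A).
\end{equation}
The M\"obius transformations $m_t(\zeta)=\zeta/(1-t\zeta)$, $t\in\C$, obey $m_s\circ m_t=m_{s+t}$. They act on $A$ in two ways, one for each product:
$$\alpha_t(x)=x(1-tx)^{-1},\qquad \beta_t(x)=T^{-1}\big(Tx\,(1-tTx)^{-1}\big).$$
Suppose that $\sigma(x)$ lies in a closed disc $D$ which does not contain the pole of $m_t$. Then $m_t(D)$ is a closed disc. By \eqref{e disc} and the spectral mapping theorem, both elements above are defined and
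\begin{equation}\label{e moebius}
\sigma(\alpha_t(x))\subseteq m_t(D),\qquad\sigma(\beta_t(x))\subseteq m_t(D).
\end{equation}
In this situation the pole belongs to the component of $\infty$ in the complement of $\sigma(x)$ in the Riemann sphere, so that
\begin{equation}\label{e moebius hull}
\hs(\alpha_t(x))=m_t(\hs(x)).
\end{equation}

Holomorphic self-maps of the spectral unit ball were studied by Ransford and White \cite{RW}, and Ransford \cite{Ran} used them to reprove Nagasawa's theorem. The following proposition is in the same spirit. We join $\alpha_t(x)$ to $\beta_t(x)$ by larger and larger analytic discs on which the spectral radius stays bounded.

\begin{proposition}\label{p flows}
Let $\rho>0$, $\|x\|\le\rho$ and $|t|\le(48K^3\rho)^{-1}$. Then $\hs(\alpha_t(x))=\hs(\beta_t(x))$.
\end{proposition}

\begin{proof}
Let $D=\{\zeta:|\zeta|\le\rho\}$. For $|\tau|\le3|t|$, the pole of $m_\tau$ is outside $D$ and $m_\tau(D)\subseteq2D$. For an integer $k\ge2$ and $|s|<2k$, we define
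$$y_k(s)=\big(\beta_{st/k}\circ\alpha_{(1-s)t/k}\big)^k(x),$$
a composition of $2k$ maps. The partial sums of the $2k$ parameters have the form $jt/k$ or $(j-s)t/k$ with $0\le j\le k$, so they have modulus at most $3|t|$. If $\tau$ and $\tau+\tau'$ are consecutive partial sums, then
$$1-\tau'm_\tau(\zeta)=\frac{1-(\tau+\tau')\zeta}{1-\tau\zeta}\neq0\qquad(\zeta\in D).$$
Thus \eqref{e moebius} applies at every step. It shows that $y_k$ is well defined and holomorphic on $|s|<2k$, and that
\begin{equation}\label{e yk}
\sigma(y_k(s))\subseteq2D,\qquad y_k(0)=\alpha_t(x),\qquad y_k(1)=\beta_t(x).
\end{equation}

Next we bound the norm of $y_k(s)$ for $|s|\le2$. In this range each of the $2k$ parameters $\tau$ satisfies $|\tau|\le3|t|/k$. If $\|y\|\le2\rho$, then $\|\tau Ty\|\le1/2$, and therefore
$$\|\beta_\tau(y)-y\|=\big\|\tau\,T^{-1}\big((Ty)^2(1-\tau Ty)^{-1}\big)\big\|\le8K^3\rho^2|\tau|\le\frac{\rho}{2k}.$$
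The same estimate holds for $\alpha_\tau$. By induction on the steps, $\|y_k(s)\|\le2\rho$ for $|s|\le2$. The Cauchy estimates now show that the family $(y_k)_{k\geq 2}$ is equicontinuous at $0$ and at $1$.

Let $q$ be a polynomial and $M=\max_{2D}|q|$. By (S1) and \eqref{e yk}, the function $u_k(s)=r(q(y_k(s)))$ is subharmonic on $|s|<2k$ and bounded by $M$. Its values at $0$ and $1$ do not depend on $k$; call them $u(0)$ and $u(1)$. Let $\{s_0,s_1\}=\{0,1\}$ and $c>u(s_0)$. Equicontinuity and the upper semicontinuity of $r$ give $\eta\in(0,1)$ such that $u_k(s)\le c$ for $|s-s_0|\le\eta$ and all $k$. The maximum principle on the annulus $\eta\le|s-s_0|\le k$ yields
$$u(s_1)\le c+M\,\frac{\log(1/\eta)}{\log(k/\eta)}.$$
Letting $k\to\infty$ and then $c\downarrow u(s_0)$, we get $u(s_1)\le u(s_0)$. By symmetry $u(0)=u(1)$. Since $q$ was arbitrary, \eqref{e hull} completes the proof.
\end{proof}

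\begin{theorem}\label{t hull}
Let $T:A\to B$ be a bounded, bijective, unital spectral isometry between Banach algebras. Then $\hs(Tx)=\hs(x)$ for every $x\in A$. In particular, this holds for every unital surjective spectral isometry between semisimple Banach algebras.
\end{theorem}

\begin{proof}
Let $U$ be the unbounded component of $\C\setminus(\sigma(x)\cup\sigma(Tx))$. For $\lambda\in U$ consider the following two elements of $A$:
$$R(\lambda)=(\lambda-x)^{-1},\qquad S(\lambda)=T^{-1}\big((\lambda-Tx)^{-1}\big).$$
We claim that
\begin{equation}\label{e RS}
\hs(R(\lambda))=\hs(S(\lambda))\qquad(\lambda\in U).
\end{equation}
For large $|\lambda|$ we have $R(\lambda)=\lambda^{-1}+\lambda^{-2}\alpha_{1/\lambda}(x)$ and $S(\lambda)=\lambda^{-1}+\lambda^{-2}\beta_{1/\lambda}(x)$, so the equality follows from Proposition \ref{p flows}.

Now fix any $\lambda\in U$. For small $t$ we have $R(\lambda-t)=\alpha_t(R(\lambda))$ and $S(\lambda-t)=\beta_t(S(\lambda))$. By \eqref{e moebius hull} and Proposition \ref{p flows}, applied to $S(\lambda)$,
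$$\hs(R(\lambda-t))=m_t\big(\hs(R(\lambda))\big),\qquad\hs(S(\lambda-t))=m_t\big(\hs(S(\lambda))\big).$$
As $m_t$ is injective, the set where equality holds in \eqref{e RS} and the set where it fails are both open. The claim follows because $U$ is connected.

In particular $r((\lambda-x)^{-1})=r(S(\lambda))=r((\lambda-Tx)^{-1})$, that is,
$$\dist(\lambda,\sigma(x))=\dist(\lambda,\sigma(Tx))\qquad(\lambda\in U).$$
At a boundary point of $U$ one of these distances vanishes, hence both do. So $U$ is open and closed in $\C\setminus\sigma(x)$ and in $\C\setminus\sigma(Tx)$, and it is the unbounded component of each. The last assertion follows from Lemma \ref{l bounded}.
\end{proof}

The second property carried over by $T$ is uniform semisimplicity.

\begin{proposition}\label{p transfer}
If $A$ is uniformly semisimple with constant $\kappa$, then $B$ is uniformly semisimple with constant $4\kappa K^2$.
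\end{proposition}

\begin{proof}
Let $b=Ta$ and $\varepsilon>\nu(b)$. By Lemma \ref{l nu}$(b)$,
$$r(a+v)=r(b+Tv)<\varepsilon+K\|v\|\qquad(v\in A).$$
Hence $r(a)<\varepsilon$, and $\lambda-a-v$ is invertible for $|\lambda|=2\varepsilon$ and $\|v\|<\varepsilon/K$. Lemma \ref{l nu}$(a)$ gives $\|(\lambda-a)^{-1}\|\le\kappa K/\varepsilon$ for $|\lambda|=2\varepsilon$. Therefore
$$\|a\|=\Big\|\frac1{2\pi i}\int_{|\lambda|=2\varepsilon}\lambda(\lambda-a)^{-1}d\lambda\Big\|\le4\kappa K\varepsilon,$$
and $\|b\|\le4\kappa K^2\varepsilon$.
\end{proof}

\section{Spectral isometries and invertibility preservers on C$^*$-algebras}

We begin with the reduction to one self-adjoint element, in the manner of \cite{AP}. The idea of recognising an idempotent from the behaviour of the spectrum under small perturbations is due to Aupetit \cite{Aup00}. Here we apply it to projections which exist only in the second dual. A continuous function cannot jump from $0$ to $1$, but it can travel from one to the other along a path which avoids any given third point.

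\begin{proposition}\label{p local}
Let $T$ be a unital linear map from a C$^*$-algebra $A$ onto a uniformly semisimple Banach algebra $B$. If $\sigma(Tx)\subseteq\hs(x)$ for every $x\in A$, then $T$ is a Jordan homomorphism.
\end{proposition}

\begin{proof}
By (S3), $T$ is bounded. Choose $K$ such that every $w\in B$ has a preimage of norm at most $K\|w\|$, and let $\kappa$ be the constant of $B$. By Lemma \ref{l bidual}, $B^{**}$ is a Banach algebra with separately weak$^*$ continuous product.

Fix $h=h^*\in A$ and a finite union $J$ of bounded intervals of the form $(s,t]$. Put $P=\Phi_h(\chi_J)\in B^{**}$. We claim that $\lambda-P$ is invertible for every $\lambda\in\C\setminus\{0,1\}$, with
\begin{equation}\label{e resolvent}
\|(\lambda-P)^{-1}\|\le\frac{\kappa K}{\delta},\qquad\hbox{where }\delta=\min\{|\lambda|,|\lambda-1|\}.
\end{equation}

Suppose that $\operatorname{Im}\lambda\ge0$; in the other case, reflect the following construction in the real axis. Let $\Lambda$ be the ray $\{\lambda+i\tau:\tau\ge0\}$. Let $\Gamma$ be the polygonal path with successive vertices $0$, $-i\delta$, $1-i\delta$, $1$, parametrised by a continuous map $\gamma:[0,1]\to\Gamma$ with $\gamma(0)=0$ and $\gamma(1)=1$. Then $\dist(\Lambda,\Gamma)\ge\delta$. Choose continuous functions $u_k:\sigma(h)\to[0,1]$ converging pointwise to $\chi_J$, and put $g_k=\gamma\circ u_k$. The sequence $(g_k)$ is bounded and also converges pointwise to $\chi_J$.

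The element $x_k=g_k(h)$ is normal and its spectrum lies in $\Gamma$. Hence $\|(\mu-x_k)^{-1}\|\le1/\delta$ for all $\mu\in\Lambda$. If $v\in A$ and $\|v\|<\delta$, it follows that $\sigma(x_k+v)$ misses the unbounded connected set $\Lambda$, so $\lambda\notin\hs(x_k+v)$. By hypothesis, $\lambda-Tx_k-Tv$ is invertible. Thus $\lambda-Tx_k-w$ is invertible for every $w\in B$ with $\|w\|<\delta/K$. By Lemma \ref{l nu}$(a)$, the elements $R_k=(\lambda-Tx_k)^{-1}$ satisfy
\begin{equation}\label{e Rk}
\|R_k\|\le\kappa\,\nu(R_k)\le\kappa K/\delta .
\end{equation}

Let $R\in B^{**}$ be a weak$^*$ cluster point of $(R_k)$. By Lemma \ref{l bidual},
$$(\lambda-P)R_k-1=(Tx_k-P)R_k\longrightarrow0$$
in the weak$^*$ topology. Separate weak$^*$ continuity gives $(\lambda-P)R=1$, and in the same way $R(\lambda-P)=1$. Since $\|R\|\le\kappa K/\delta$, this proves \eqref{e resolvent}.

By \eqref{e resolvent}, the function $\lambda\mapsto\lambda(\lambda-1)(\lambda-P)^{-1}$ has removable singularities at $0$ and $1$, so it is entire. The coefficient of $\lambda^{-1}$ in its Laurent expansion at infinity is $P^2-P$. Hence $P^2=P$.

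Now let $J_1,\dots,J_n$ be disjoint intervals of the form $(s,t]$, and let $P_j=\Phi_h(\chi_{J_j})$. We have shown that every $P_j$ is an idempotent, and so is $P_i+P_j$ for $i\ne j$. Therefore $P_iP_j+P_jP_i=0$ for $i\neq j$, and $\Phi_h(g)^2=\Phi_h(g^2)$ for every linear combination $g$ of the $\chi_{J_j}$. The identity function on $\sigma(h)$ is a uniform limit of such step functions, so $(Th)^2=T(h^2)$. Polarisation gives $T(ab+ba)=TaTb+TbTa$ for self-adjoint $a,b$, and bilinearity extends this to all $a,b\in A$.
\end{proof}

Surjectivity cannot be omitted, even in finite dimensions.

\begin{example}\label{ex}
Define $T:\C^2\to M_3(\C)$ by
$$T(a,b)=\begin{pmatrix}a&a-b&0\\0&a&0\\0&0&b\end{pmatrix}.$$
This map is unital and preserves spectra, but $T(1,0)$ is not an idempotent. Its resolvent has a double pole at $1$, so the estimate \eqref{e resolvent} fails.
\end{example}

We can now describe the spectral isometries.

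\begin{theorem}\label{t isometry}
Let $A$ and $B$ be semisimple Banach algebras, at least one of which is a C$^*$-algebra. Then every unital surjective spectral isometry $T:A\to B$ is a Jordan isomorphism.
\end{theorem}

\begin{proof}
By Lemma \ref{l bounded}, $T$ is a bounded bijection with bounded inverse. Replacing $T$ by $T^{-1}$ if necessary, we may assume that $A$ is a C$^*$-algebra. Then $B$ is uniformly semisimple by Proposition \ref{p transfer}, and $\sigma(Tx)\subseteq\hs(x)$ for all $x$ by Theorem \ref{t hull}. Proposition \ref{p local} applies.
\end{proof}

It remains to treat Kaplansky's problem, in which $T$ need not be injective and invertibility is preserved in one direction only. In the next three statements, $A$ is a Banach algebra, $B$ is a semisimple Banach algebra, and $T:A\to B$ is a unital linear surjection which maps invertible elements to invertible elements. Then $\sigma(Tx)\subseteq\sigma(x)$, and $T$ is bounded by (S3). We fix $K\ge\max\{1,\|T\|\}$ such that every $w\in B$ has a preimage of norm at most $K\|w\|$. For $y\in A$ we put
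$$N_1(y)=\sup_{\|v\|\le1}r(T(vy)),\qquad N_2(y)=\sup_{\|v\|\le1}r(T(yv)).$$
The combination of exponentials with Liouville's theorem in the next proof is a standard device in the subject (compare \cite{Aup91,MSz}).

\begin{lemma}\label{l Liouville}
Let $y\in A$.
\begin{enumerate}[$(a)$]
\item $r(T(x^{-1}y))=r((Tx)^{-1}Ty)=r(T(yx^{-1}))$ for every $x\in\exp A$.
\item $N_j(y)\le6K\nu(Ty)$ and $\nu(Ty)\le6KN_j(y)$ for $j=1,2$.
\item The kernel of $T$ is a closed two-sided ideal of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Write $x=e^a$ and $c=x^{-1}y$. For $\lambda\in\C$ and $\zeta\notin\sigma(c)$, the element
$$\zeta\,T(e^{\lambda a})-T(e^{\lambda a}c)=T\big(e^{\lambda a}(\zeta-c)\big)$$
is invertible. So the subharmonic function $\lambda\mapsto r\big(T(e^{\lambda a})^{-1}T(e^{\lambda a}c)\big)$ is bounded by $r(c)$ on $\C$, and hence constant. Its values at $0$ and $1$ give the first equality. The same argument, with the order of all products reversed, gives $r(T(yx^{-1}))=r(Ty\,(Tx)^{-1})$, and this equals $r((Tx)^{-1}Ty)$.

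$(b)$ Let $|t|=1/(4K)$. Given $v\in A$ with $\|v\|\le1$, the element $x=(1+tv)^{-1}$ satisfies $\|x-1\|\le1/(3K)$. Thus $x\in\exp A$ and $\|(Tx)^{-1}\|\le3/2$. By $(a)$,
$$r(Ty+tT(vy))=r(Ty+tT(yv))=r((Tx)^{-1}Ty)\le\tfrac32\nu(Ty).$$
Lemma \ref{l nu}$(c)$ yields the first inequality.

Given $w\in B$ with $\|w\|\le1$, we can write $(1+tw)^{-1}=Tx$ with $\|x-1\|\le1/3$. Then $x\in\exp A$ and $\|x^{-1}\|\le3/2$. By $(a)$,
$$r(Ty+t\,wTy)=r((Tx)^{-1}Ty)\le\tfrac32N_j(y)\qquad(j=1,2),$$
and Lemma \ref{l nu}$(c)$ yields the second inequality.

$(c)$ By $(b)$ and the semisimplicity of $B$, the kernel is the zero set of $N_1$ and also that of $N_2$. Moreover, $N_1(vy)\le\|v\|N_1(y)$ and $N_2(yv)\le\|v\|N_2(y)$.
\end{proof}

\begin{proposition}\label{p range}
If $A$ is a C$^*$-algebra, then $B$ is uniformly semisimple with constant $6K^2$.
\end{proposition}

\begin{proof}
Let $y\in A$ and $c>6K\nu(Ty)$. Let $d=\max\{(y^*y)^{1/2},c\}$, an invertible element defined by the continuous functional calculus. Put
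$$e=d^{-2}y^*y,\qquad y_1=c\,yd^{-1},\qquad y_2=y-y_1=y(1-cd^{-1}).$$
The functional calculus shows that
$$0\le e\le1,\qquad\|d^{-2}y^*\|\le1/c,\qquad\|y_1\|\le c,\qquad y_2e=y_2.$$
By Lemma \ref{l Liouville}$(b)$, $r(Te)\le N_1(y)/c<1$. Hence the inverses $(1-tTe)^{-1}$ exist and are uniformly bounded for $t\in[0,1]$.

Let $v\in A$ and $z=vy_2$, so that $ze=z$. For $0\le t<1$ we have $1-te\in\exp A$ and $z=(1-t)\,z(1-te)^{-1}$. Lemma \ref{l Liouville}$(a)$ gives
$$r(Tz)=(1-t)\,r\big((1-tTe)^{-1}Tz\big).$$
Letting $t\to1$ we find $r(Tz)=0$. Thus $N_1(y_2)=0$, and $Ty_2=0$ by Lemma \ref{l Liouville}$(b)$. Consequently $\|Ty\|=\|Ty_1\|\le Kc$. This holds for every $c>6K\nu(Ty)$, as required.
\end{proof}

\begin{proposition}\label{p quotient}
If $B$ is uniformly semisimple, then the bijection $\widetilde T:A/\ker T\to B$ induced by $T$ is a bounded unital spectral isometry.
\end{proposition}

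\begin{proof}
By Lemma \ref{l Liouville}$(c)$, $A/\ker T$ is a Banach algebra. Let $\pi$ be the quotient map, let $\kappa$ be the constant of $B$, and fix $y\in A$.

Suppose that $|\mu|>r(\pi y)$. Then $\mu-\pi y$ is an exponential, so it equals $\pi x$ for some $x\in\exp A$. Hence $\mu-Ty=Tx$ is invertible, which shows that $r(Ty)\le r(\pi y)$. Moreover, Lemma \ref{l Liouville}$(a)$ gives
$$N_2(x^{-1})=\sup_{\|v\|\le1}r((Tx)^{-1}Tv)\le K\|(\mu-Ty)^{-1}\|.$$
Together with Lemma \ref{l Liouville}$(b)$, this implies
$$\|(\mu-\pi y)^{-1}\|\le K\|T(x^{-1})\|\le\kappa K\,\nu(T(x^{-1}))\le6\kappa K^3\|(\mu-Ty)^{-1}\|.$$
Now let $\mu$ tend to a point $\lambda\in\sigma(\pi y)$ with $|\lambda|=r(\pi y)$. The left-hand side tends to infinity, so $\lambda\in\sigma(Ty)$. Therefore $r(Ty)=r(\pi y)$.
\end{proof}

\begin{theorem}\label{t Kaplansky}
Let $T:A\to B$ be a unital linear map from a Banach algebra onto a semisimple Banach algebra, and suppose that $T$ maps invertible elements to invertible elements. If $A$ or $B$ is a C$^*$-algebra, then $T$ is a Jordan homomorphism.
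\end{theorem}

\begin{proof}
If $A$ is a C$^*$-algebra, then $B$ is uniformly semisimple by Proposition \ref{p range}, and Proposition \ref{p local} applies.

If $B$ is a C$^*$-algebra, then $\widetilde T:A/\ker T\to B$ is a bounded, bijective, unital spectral isometry by Proposition \ref{p quotient}. Applying Proposition \ref{p transfer} to $\widetilde T^{-1}$, we see that $A/\ker T$ is semisimple. By Theorem \ref{t isometry}, $\widetilde T$ is a Jordan isomorphism, and so $T=\widetilde T\circ\pi$ is a Jordan homomorphism.
\end{proof}

\begin{remark}
For two arbitrary semisimple Banach algebras, Theorem \ref{t hull} reduces the problem on spectral isometries to the corresponding problem for maps which preserve the polynomial hull of the spectrum. Our methods do not decide the latter, because Proposition \ref{p local} needs the continuous functional calculus on one side.
\end{remark}

\begin{thebibliography}{99}

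\bibitem{AP} M. Apazoglou and A.M. Peralta, \emph{Linear isometries between real JB$^*$-triples and C$^*$-algebras}, arXiv:1309.3838.

\bibitem{Aup91} B. Aupetit, \emph{A Primer on Spectral Theory}, Springer, New York, 1991.

\bibitem{Aup00} B. Aupetit, \emph{Spectrum-preserving linear mappings between Banach algebras or Jordan--Banach algebras}, J. London Math. Soc. (2) \textbf{62} (2000), 917--924.

\bibitem{BS} M. Bre\v{s}ar and P. \v{S}emrl, \emph{Linear maps preserving the spectral radius}, J. Funct. Anal. \textbf{142} (1996), 360--368.

\bibitem{CHNRR} M.-D. Choi, D. Hadwin, E. Nordgren, H. Radjavi and P. Rosenthal, \emph{On positive linear maps preserving invertibility}, J. Funct. Anal. \textbf{59} (1984), 462--469.

\bibitem{CM} C.-H. Chu and M. Mackey, \emph{Isometries between JB$^*$-triples}, Math. Z. \textbf{251} (2005), 615--633.

\bibitem{CW} C.-H. Chu and N.-C. Wong, \emph{Isometries between C$^*$-algebras}, Rev. Mat. Iberoamericana \textbf{20} (2004), 87--105.

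\bibitem{CR} C. Costara and D. Repov\v{s}, \emph{Spectral isometries onto algebras having a separating family of finite-dimensional irreducible representations}, J. Math. Anal. Appl. \textbf{365} (2010), 605--608.

\bibitem{Dal} H.G. Dales, \emph{Banach Algebras and Automatic Continuity}, Clarendon Press, Oxford, 2000.

\bibitem{Haa} U. Haagerup, \emph{The Grothendieck inequality for bilinear forms on C$^*$-algebras}, Adv. Math. \textbf{56} (1985), 93--116.

\bibitem{HK} L.A. Harris and R.V. Kadison, \emph{Affine mappings of invertible operators}, Proc. Amer. Math. Soc. \textbf{124} (1996), 2415--2422.

\bibitem{Kad} R.V. Kadison, \emph{Isometries of operator algebras}, Ann. of Math. \textbf{54} (1951), 325--338.

\bibitem{Kap} I. Kaplansky, \emph{Algebraic and Analytic Aspects of Operator Algebras}, CBMS Regional Conf. Ser. in Math. 1, Amer. Math. Soc., Providence, 1970.

\bibitem{Mat} M. Mathieu, \emph{A collection of problems on spectrally bounded operators}, Asian-Eur. J. Math. \textbf{2} (2009), 487--501.

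\bibitem{MS02} M. Mathieu and G.J. Schick, \emph{First results on spectrally bounded operators}, Studia Math. \textbf{152} (2002), 187--199.

\bibitem{MS03} M. Mathieu and G.J. Schick, \emph{Spectrally bounded operators from von Neumann algebras}, J. Operator Theory \textbf{49} (2003), 285--293.

\bibitem{MSz} M. Mathieu and F. Schulz, \emph{Invertibility preserving mappings onto finite C$^*$-algebras}, Studia Math. (2023).

\bibitem{Nag} M. Nagasawa, \emph{Isomorphisms between commutative Banach algebras with an application to rings of analytic functions}, K\=odai Math. Sem. Rep. \textbf{11} (1959), 182--188.

\bibitem{Ran} T.J. Ransford, \emph{A Cartan theorem for Banach algebras}, Proc. Amer. Math. Soc. \textbf{124} (1996), 243--247.

\bibitem{RW} T.J. Ransford and M.C. White, \emph{Holomorphic self-maps of the spectral unit ball}, Bull. London Math. Soc. \textbf{23} (1991), 256--262.

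\end{thebibliography}

\end{document}
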